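\documentclass[reqno,10pt]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\inter}{\mathrm{int}\,}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\osc}{\mathrm{osc}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\E}{\mathcal{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\begin{document}
\begin{center}
{\bf \Large Symmetric Homoclinic and Periodic Orbits in the Planar
Restricted Circular Three Body Problem for All Mass Ratios}

\vskip \baselineskip Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that for every mass ratio, and all energies slightly above the first
critical value, the Planar Restricted Circular Three Body Problem has, on each
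side of the neck, infinitely many orbits homoclinic to the Lyapunov orbit and
infinitely many symmetric periodic orbits. For unequal masses the same holds on
the inner side of the second neck. At the first neck, outside a proper analytic
subset of the parameters, we obtain infinitely many symmetric transverse
homoclinic orbits and symbolic dynamics with transitions between the primaries.
Homoclinic orbits of this kind were known for particular parameters and for mass
ratios near $0$ or $1/2$. The proof compares action with rotation and uses
neither a computer nor a global surface of section.
\end{abstract}

\section{Introduction.}

In the Planar Restricted Circular Three Body Problem (PCR3BP) a neck opens at
the collinear libration point $L_i$ when the Jacobi constant $C$ drops below a
critical value $C_i$. The neck contains a hyperbolic periodic orbit, the
Lyapunov orbit $L_i^*$. Its invariant manifolds decide which trajectories pass
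the neck \cite{Co}, and their intersections govern the transport of comets
\cite{KLMR}. For the parameters of the comet Oterma, $\mu=0.0009537$ and
$C=3.03$, Wilczak and Zgliczy\'nski gave computer assisted proofs that such
intersections exist \cite{WZ}, and that they are accompanied by symbolic
dynamics and infinitely many symmetric periodic and homoclinic orbits
\cite{WZ2}. Capi\'nski \cite{Ca} verified transversality on an interval of
energies for the Sun--Jupiter system.

The earlier theorems on families of mass ratios are perturbative in $\mu$.
McGehee \cite{McG} and Llibre, Mart\'inez and Sim\'o \cite{LMS} studied
homoclinic orbits for small $\mu$. The strongest results known to us are those
of Liu and Salom\~ao. Using finite energy foliations they obtained infinitely
many periodic and homoclinic orbits for $\mu$ near $1/2$ and $C$ slightly below
$C_1$ \cite{LS1}, and for small $\mu$ and $C$ ranging from $C_1$ to slightly
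below $C_2$ \cite{LS2}. They deduce positive entropy under the assumption that
the stable and unstable branches do not coincide.

Here the restriction on the mass ratio is removed. We prove the following for
the flow with regularized collisions.
\begin{itemize}
\item For \emph{every} $\mu\in(0,1)$ and all $C$ slightly below $C_1$, the Sun
region and the Jupiter region each contain infinitely many orbits homoclinic to
$L_1^*$, at least two of them symmetric, and infinitely many symmetric periodic
orbits. For every $\mu\ne1/2$ and all $C$ slightly below $C_2$ the same is true
of $L_2^*$ and the region inside the second neck (Theorems~\ref{thm:hom},
\ref{thm:symhom}, \ref{thm:symper}).

\item In each of these cases either the stable and unstable branches coincide,
or there are infinitely many symmetric transverse homoclinic orbits and
infinitely many symmetric periodic orbits, all free of collisions.

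\item At $L_1$ the branches can coincide only on a proper analytic subset of the
parameters $(\mu,C)$. Off this subset there is symbolic dynamics on three
symbols, the comet can visit the two primaries in any order, and palindromic
itineraries are realized by symmetric orbits (Theorems~\ref{thm:exc},
\ref{thm:symdyn}).

\item For every $\mu\in(0,1)$ and \emph{every} $C\in(C_2,C_1)$ the bounded
component of the energy level is of contact type and has infinitely many
periodic orbits (Theorem~\ref{thm:contact}). The contact property was known
down to slightly below $C_1$ \cite{AFKP}, and in this whole range for small
$\mu$ \cite{LS2}.
\end{itemize}
The admissible distance from $C$ to the critical value is not made explicit, so
our theorems do not reach the Oterma energy. What remains open is listed in
Remark~\ref{rem:open}.

The main new element is a replacement for the global section. By recurrence,
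almost every trajectory which enters a region through the neck leaves it again.
To produce a homoclinic orbit one has to exclude that the trajectories which
leave are shielded from the invariant manifolds of $L_i^*$ by trajectories
trapped near some other invariant set. In \cite{McG,LS1,LS2} this is done by
surfaces transverse to the flow. We use two observations instead.
\begin{itemize}
\item Up to a bounded term, the action of a trajectory is the integral of
$\dot x^2+Ky^2$, where $K>0$ in the regions considered.
\item An arc of initial conditions which ends at a trapped trajectory would
leave the region as an embedded spiral in a disc of small area. Each turn of
the spiral costs a full turn of the linearized flow and gains at most that area
in action. Only $L_i^*$ itself rotates so fast relative to its action.
\end{itemize}
Once one homoclinic orbit is found, others are obtained from the infinite twist
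in the neck and from reversibility. This part follows known ideas
\cite{CR,dPS,LS2}. As in \cite{WZ2}, symmetric periodic orbits are detected by
the method of DeVogelaere \cite{dV}.

Section~\ref{sec:descr} describes the system and the sections in the neck.
Section~\ref{sec:action} contains the comparison of action and rotation.
Homoclinic orbits are constructed in Section~\ref{sec:hom} and symmetric orbits
in Section~\ref{sec:sym}. Section~\ref{sec:symdyn} treats the exceptional
parameters and the symbolic dynamics. It relies on an analysis of small $\mu$,
given in the Appendix.

\section{Description of the system.}\label{sec:descr}

The Sun, of mass $1-\mu$, and Jupiter, of mass $\mu$, rest at $(-\mu,0)$ and
$(1-\mu,0)$ in the rotating frame. These names are only labels, since $\mu$ is
any number in $(0,1)$. If $r_1,r_2$ are the distances to the primaries, then
\begin{gather*}
 \ddot x-2\dot y=\Omega_x,\qquad \ddot y+2\dot x=\Omega_y,\\
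 \Omega=(1-\mu)\Big(\frac{r_1^2}2+\frac1{r_1}\Big)
        +\mu\Big(\frac{r_2^2}2+\frac1{r_2}\Big).
\end{gather*}
The Jacobi constant is $C=2\Omega-\dot x^2-\dot y^2$. The system is Hamiltonian,
with $H=-C/2$, momenta $\dot x$ and $\dot y+2x$, and Liouville form
\[
 \alpha=\dot x\,dx+(\dot y+2x)\,dy .
\]
The point $L_1$ lies between the primaries, $L_2$ behind the lighter one and
$L_3$ behind the heavier one. All three are saddle-centers. The values
$C_i=2\Omega(L_i)$ satisfy $C_1>C_2\ge C_3$, with equality only for $\mu=1/2$
\cite{Sz}.

\subsection{Regularization and symmetry.}
Put $x+iy=\frac12-\mu+\frac12\cos w$ with $w\in\mathbb C/2\pi\mathbb Z$, and let
$P$ be the momentum conjugate to $w$. Then
\begin{equation}\label{eq:reg}
 r_1r_2\,(H+C/2)=\tfrac12|P-m(w)|^2-r_1r_2\,(\Omega-C/2),
\end{equation}
where $m$ is the pull-back of $2x\,dy$. The right side is analytic in
$(w,P,\mu,C)$. Let $\M$ be its zero level divided by the free involution
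$(w,P)\mapsto(-w,-P)$, and let $\phi$ be its flow on $\M$. This flow preserves a
smooth volume and is a time change of the PCR3BP. Collisions form two analytic
circles transverse to the flow. The form $\alpha=P\cdot dw$ is analytic on $\M$
and vanishes along these circles. A dot always refers to the physical time $t$.
Durations refer to $\phi$ unless they are called physical.

The map $R(x,y,\dot x,\dot y)=(x,-y,-\dot x,\dot y)$ extends to an analytic
involution of $\M$ which reverses the flow, and $R^*\alpha=-\alpha$. It reverses
the area form transverse to the flow, so its fixed set $\Fix(R)$ is an analytic
curve transverse to the flow. An orbit is \emph{symmetric} if it is
$R$-invariant, or equivalently if it meets $\Fix(R)$. An orbit which meets
$\Fix(R)$ at two different times is periodic.

\subsection{The three regions.}
Let $K=(1-\mu)r_1^{-3}+\mu r_2^{-3}-1$. Then
\begin{equation}\label{eq:K}
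 \Omega_y=-Ky,\qquad \Omega_x=-Kx+\mu(1-\mu)(r_2^{-3}-r_1^{-3}).
\end{equation}
The sign of $\Omega_y$ was already used by Birkhoff \cite{Bi}. Let
$x_-<x_1<x_+$ be the abscissae of the collinear points, and let
$Q=\{x_-\le x\le x_+,\ K\ge0\}$, with the primaries included.

\begin{lem}\label{lem:hill}
The set $Q$ is compact, and $K>0$ at the collinear points. On $\partial Q$ we
have $2\Omega<C_2$, except possibly at $L_2$ and $L_3$. On $Q\cap\{x=x_1\}$ we
have $2\Omega<C_1$, except at $L_1$.
\end{lem}
\begin{proof}
At $(x_\pm,0)$ we have $\Omega_x=0$, so (\ref{eq:K}) gives $K>0$. The function
$K$ increases along the axis from these points towards the primaries. It is
positive between the primaries, where $r_1,r_2<1$. Since $K$ decreases strictly
in $|y|$ to $-1$, we get $Q=\{x_-\le x\le x_+,\ |y|\le g(x)\}$ with a smooth
$g>0$. By (\ref{eq:K}), $\Omega$ decreases strictly in $|y|$ on $Q$. This
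settles the three vertical segments. On the upper boundary
\[
 \frac{d}{dx}\Omega(x,g(x))=\mu(1-\mu)(r_2^{-3}-r_1^{-3}),
\]
which changes sign once, from negative to positive. So the maximum there is
attained at an end point.
\end{proof}

We consider the following regions, each with its libration point $L$ and
critical value $C_L$:
\[
\begin{array}{lll}
 S=Q\cap\{2\Omega\ge C_1,\ x\le x_1\}, & L=L_1,\\
 J=Q\cap\{2\Omega\ge C_1,\ x\ge x_1\}, & L=L_1,\\
 SJ=Q\cap\{2\Omega\ge C_2\}, & L=L_2, & \mu\ne1/2 .
\end{array}
\]
By Lemma~\ref{lem:hill} each is compact, satisfies $K>0$, and touches the rest
of Hill's region $\{2\Omega\ge C_L\}$ only at $L$. The part $\N_0$ of the
critical level lying over the region is therefore compact and invariant, and $L$
is its only equilibrium.

We fix one region and a mass ratio $\mu_0$, and take $(\mu,C)$ close to
$(\mu_0,C_L(\mu_0))$ with $C<C_L(\mu)$. The Lyapunov orbit is written $L^*$.

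\subsection{Poincar\'e sections in the neck.}\label{subsec:neck}
By Moser's theorem (\cite{Mo}, and \cite{Gi} for the canonical form) there are
analytic coordinates near $L$, with conjugate pairs $(a,b)$ and $(v,u)$, in
which
\[
 H=H(L)+h(I,Z),\qquad I=\tfrac12(a^2+b^2),\qquad Z=uv .
\]
Here $h=\omega I-\lambda Z+\cdots$ with $\omega,\lambda>0$. The only divisors in
the construction are $j\lambda+il\omega$ with integers $(j,l)\ne(0,0)$. They
stay away from zero for complex $\mu$ near $\mu_0$, so the convergence is
uniform and the coordinates are analytic in $\mu$. With $\zeta=a-ib$ and
$\Lambda=-h_Z$, the flow in physical time is
\begin{equation}\label{eq:local}
 (\zeta,u,v)\mapsto(e^{ih_It}\zeta,\ e^{\Lambda t}u,\ e^{-\Lambda t}v).
\end{equation}
The form $\alpha$ differs by an exact form from
\[
 \alpha_0=\tfrac12\im(\bar\zeta\,d\zeta)+\tfrac12(u\,dv-v\,du).
\]

On $\M$ the variable $I$ is an analytic function of $Z$, with derivative close
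to $\lambda/\omega$. Its value $I_0>0$ at $Z=0$ tends to zero as $C\to C_L$.
The orbit $L^*$ is $\{u=v=0\}$. Let $B(\rho)$ be the part of $\M$ near $L$ with
$|u|,|v|\le\rho$. We fix a small $\delta>0$ and assume $I_0\ll\delta^2$.

Near $L$ the critical level consists of the cones $u,v\ge0$ and $u,v\le0$. We
choose the signs so that the first belongs to $\N_0$. The sphere
$B(\delta)\cap\{u+v=0\}$ cuts off from $\M$ a compact set $\N$. It consists of
$B(\delta)\cap\{u+v\ge0\}$ and a small deformation of $\N_0\setminus B(\delta)$,
so $K>0$ on $\N$.

The faces $\Pi^u=\{u=\delta\}$ and $\Pi^s=\{v=\delta\}$ of $B(\delta)$ are
transverse to the flow, and $\zeta$ is a coordinate on each. They contain the
discs
\[
 D^u=\{u=\delta,\ v\le0\},\qquad D^s=\{v=\delta,\ u\le0\}.
\]
Both discs are given by $I\le I_0$ and have area $2\pi I_0$. The orbits through
their boundaries $c^u$ and $c^s$ form branches $W^u$ and $W^s$ of the unstable
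and stable manifolds of $L^*$.

The following facts are read off from (\ref{eq:local}), see \cite{Co}. An orbit
enters $\N$ precisely when it is about to cross $\inter D^u$, and it leaves $\N$
precisely when it has just crossed $\inter D^s$. While it stays in $\N$ it meets
each disc at most once. Since $\N$ has finite volume, \emph{the forward orbit of
almost every point of $D^u$ meets $D^s$}.

The symmetry $R$ preserves $L^*$ and $\N_0$. Hence it exchanges $W^u$ with $W^s$
and preserves the two sides of the neck. In particular it preserves the class of
trajectories which pass close to $L^*$ with $u,v>0$, because these are the ones
that arrive along $W^s$ and depart along $W^u$.

\section{Action and rotation.}\label{sec:action}

\subsection{The action.}
The \emph{action} of an orbit segment is $A=\int(\dot x^2+Ky^2)\,dt$.

\begin{lem}\label{lem:action}
The function $F=y(\dot y+2x)$ is continuous on $\M$, and $A$ equals $\int\alpha$
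minus the increment of $F$. Moreover:
\begin{enumerate}
\item[(a)] On a compact subset of $\M$ without equilibria, over which $K>0$, the
action of segments of duration $1$ has a positive lower bound.
\item[(b)] For each $\rho\in(0,\delta]$ there is $c(\rho)>0$ with the following
property. If $(\mu,C)$ is close enough to $(\mu_0,C_L(\mu_0))$, then
$A\ge c(\rho)$ for every segment in $\N$ of duration $1$ which starts outside
$\inter B(\rho)$.
\end{enumerate}
\end{lem}
\begin{proof}
The equations of motion and (\ref{eq:K}) give
\[
 \dot x^2+(\dot y+2x)\dot y=\dot x^2+\dot F-y(\ddot y+2\dot x)
 =\dot x^2+Ky^2+\dot F .
\]
At distance $r$ from a primary we have $F=O(r^{1/2})$, so $F$ extends
continuously to the collisions. Thus the action of a segment of duration $1$ is
continuous in the initial point and the parameters. Where $K>0$ it is
nonnegative, and it vanishes only if $y\equiv\dot x\equiv0$, that is, at an
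equilibrium. Both claims follow by compactness, applied to $\N_0$ in the case of
(b).
\end{proof}

The next theorem is not used later. It is our only result for the whole range
between the first two critical values.

\begin{thm}\label{thm:contact}
For every $\mu\in(0,1)$ and $C_2<C<C_1$, the component of $\M$ over the bounded
part of Hill's region is of contact type and has infinitely many geometrically
different periodic orbits.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:hill}, part (a) of Lemma~\ref{lem:action} applies to this
component. So for large $T$ we have $\int\alpha>0$ on all segments of duration
$T$. The form $T^{-1}\int_0^T\phi_s^*\alpha\,ds$ is then a primitive of
$d\alpha$ which is positive on the vector field. It is a contact form, and its
Reeb flow is a time change of $\phi$.

The component is $\Real P^3\#\Real P^3$ \cite{LS1}. A Reeb flow on a closed
connected three-manifold, with torsion first Chern class, has two or infinitely
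many simple periodic orbits \cite{CHHL2}. If it has two, the manifold is a
sphere or a lens space \cite{CHHL1}. Our manifold has finite second cohomology
and infinite fundamental group, so there are infinitely many.
\end{proof}

\subsection{The rotation.}
Identify a tangent vector $(dw,dP)\in\Real^2\times\Real^2$ with
$dw-i\,dP\in\mathbb C^2$. An oriented Lagrangian plane with positive basis
$\xi_1,\xi_2$ has the \emph{angle} $\vartheta=\arg\det(\xi_1,\xi_2)$, which is
unchanged by $(w,P)\mapsto(-w,-P)$. A plane tangent to $\M$ and containing the
vector field is Lagrangian. We transport such a plane along an orbit segment by
the linearized flow; this does not depend on the choice of time. The
\emph{rotation} $\Theta$ is the increment of a continuous branch of $\vartheta$.

\begin{lem}\label{lem:rot}
There is a constant $M_0$, independent of the parameters, such that for segments
in $\N$:
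\begin{enumerate}
\item[(a)] $|\Theta|$ is at most $M_0$ times the duration;
\item[(b)] $\Theta\ge-2\pi$;
\item[(c)] $|\Theta-h_IT|\le M_0$ for a segment in $B(\delta)$ of physical
duration $T$.
\end{enumerate}
Along an immersed curve $\ell$ in $D^s$, the angle of the plane spanned by the
vector field and $\ell'$ differs from the tangent angle of $\ell$ in the
$\zeta$-plane by a bounded function.
\end{lem}
\begin{proof}
Part (a) holds because the Hessian of (\ref{eq:reg}) is bounded over $\N$.

Part (b) is the Sturm property of Hamiltonians convex in the momenta \cite{Ar}.
Let the $2\times2$ matrices $q,p$ be the $w$ and $P$ components of a basis of
the plane. Then $e^{2i\vartheta}$ is the determinant of the unitary matrix
$(q-ip)(q+ip)^{-1}$. This matrix has the eigenvalue $-1$ exactly when
$\det q=0$. Since the Hessian of (\ref{eq:reg}) in $P$ is positive definite,
eigenvalues pass through $-1$ only counterclockwise. So neither of the two
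arguments can decrease by more than $2\pi$.

Near $L$ we may compute the angle from $(d\zeta,\,dv-i\,du)$ instead. The change
of coordinates is symplectic on a contractible neighborhood, so it alters the
angle by a bounded continuous real function. The derivative of (\ref{eq:local})
is a product of three symplectic maps: a map $\mathrm{Id}+tG$ with $G$
independent of $t$, the hyperbolic map of the $(u,v)$-plane, and the rotation of
$\zeta$. By homotopy we may apply these three paths one after another. Along the
first, the determinant is a nonvanishing polynomial in $t$ of degree at most
two, so its argument changes by at most $2\pi$. Along the second it has the form
$z_1e^{\Lambda t}+z_2e^{-\Lambda t}$, and its argument changes by at most $\pi$.
The third adds exactly $h_IT$. This proves (c).

Finally, on $D^s$ we have $|\zeta|=O(I_0^{1/2})$, $u=O(I_0/\delta)$ and
$|du|=O(I_0^{1/2}/\delta)|d\zeta|$. So the determinant of the vector field and
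$\ell'$ is $\Lambda\delta\,d\zeta(\ell')\,(1+O(I_0/\delta^2))$.
\end{proof}

\begin{lem}\label{lem:ineq}
There are $\delta'\in(0,\delta)$ and $c,M>0$ with the following property. If
$(\mu,C)$ is close enough to $(\mu_0,C_L(\mu_0))$, then every orbit segment in
$\N$ satisfies
\begin{equation}\label{eq:ineq}
 A-I_0|\Theta|\ge c\,\sigma-M,
\end{equation}
where $\sigma$ is the time it spends outside $B(\delta')$.
\end{lem}
\begin{proof}
Assume $I_0\le\delta'^2$. Divide the segment into \emph{passes}, the maximal
parts in $B(\delta')$, and the \emph{gaps} which remain.

Consider a pass of physical duration $T$. By (\ref{eq:local}),
$|Z|e^{\Lambda T}\le\delta'^2$, so $|Z|T=O(\delta'^2)$. The set $B(\delta')$ has
diameter $O(\delta')$, and $I-I_0=O(|Z|)$. Lemma~\ref{lem:action} gives
\[
 A=\int\alpha_0+O(\delta')=(Ih_I+Zh_Z)T+O(\delta')=I_0h_IT+O(\delta').
\]
By Lemma~\ref{lem:rot}(c), each pass satisfies $A-I_0|\Theta|\ge-M_1\delta'$,
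with $M_1$ independent of $\delta'$.

Between two passes the orbit leaves $B(\delta)$ and returns. Choose $\delta'$ so
small that $M_1\delta'\le c(\delta)/2$, and that the travel from $\Pi^s$ to
$B(\delta')$ takes time at least $1$. A gap between two passes then has duration
$g\ge1$. By Lemma~\ref{lem:action}(b) its action satisfies
\[
 A\ge\max\{c(\delta),\ c(\delta')g/2\}\ge c(\delta)/2+c(\delta')g/4 .
\]
A gap at either end of the segment satisfies $A\ge c(\delta')(g-1)$. In every
gap $|\Theta|\le M_0g$.

Now take $C$ so close to $C_L$ that $I_0M_0\le c(\delta')/8$, and sum. The terms
$c(\delta)/2$ pay for all passes but one. We get (\ref{eq:ineq}) with
$c=c(\delta')/8$ and $M=2c(\delta')+M_1\delta'$.
\end{proof}

From now on the parameters are assumed to satisfy Lemma~\ref{lem:ineq}.

\subsection{Arcs which leave the region.}
We write $\osc$ for the maximum of a function minus its minimum.

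\begin{lem}\label{lem:plane}
Let $\ell$ be a compact embedded $C^1$ arc in the disc
$D=\{|\zeta|^2\le2I_0\}$, and let $\beta$ be a continuous branch of its tangent
angle. Then
\[
 \Big|\int_\ell\tfrac12\im(\bar\zeta\,d\zeta)\Big|\le I_0\,(\osc\beta+\pi).
\]
\end{lem}
\begin{proof}
For $\zeta\in D$, the integral of $(\zeta-z)^{-1}$ over $z\in D$ with respect to
area is $\pi\bar\zeta$. So the integral in the lemma is $I_0$ times the average
over $z\in D$ of $\int_\ell d\arg(\zeta-z)$. It suffices to bound the latter by
$\osc\beta+\pi$ for $z\notin\ell$.

A branch $n=\log(\ell-z)$ is an embedded arc, and $\beta=\im n+\arg n'$. Let
$\im n$ be minimal at $s_1$ and maximal at $s_2$. Reversing the arc if
necessary, assume $s_1<s_2$. We use Hopf's chord argument \cite{Ho}. The angle
$\arg(n(s')-n(s))$, extended by $\arg n'(s)$ to the diagonal, has a continuous
branch on the triangle $s_1\le s\le s'\le s_2$. On the sides $s=s_1$ and
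$s'=s_2$ the chords point into the closed upper half-plane. Along these two
sides the branch thus stays in one interval of length $\pi$. Hence
$|\arg n'(s_2)-\arg n'(s_1)|\le\pi$, and $\osc\im n\le\osc\beta+\pi$.
\end{proof}

The next lemma is the key step of the paper.

\begin{lem}\label{lem:key}
Let $\gamma:[0,1]\to D^u$ be a smooth embedded arc. Assume that for every $s<1$
the forward orbit of $\gamma(s)$ meets $D^s$, and that the time $\tau(s)$ of the
first meeting is smooth on $[0,1)$. Then the forward orbit of $\gamma(1)$ also
meets $D^s$.
\end{lem}
\begin{proof}
The curve $\ell(s)=\phi_{\tau(s)}(\gamma(s))$, $s<1$, is an injective immersion
into $D^s$. Let $\beta(s)$ be its tangent angle. Let $A(s)$, $\sigma(s)$ and
$\Theta(s)$ refer to the segment from $\gamma(s)$ to $\ell(s)$ and to the plane
spanned by the vector field and $\gamma'(s)$. Terms written $O(1)$ are bounded
independently of $s$.

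The form $d\alpha$ vanishes on the strip swept by these segments. By Stokes'
theorem and Lemma~\ref{lem:action},
\[
 A(s)=\int_{\ell|_{[0,s]}}\tfrac12\im(\bar\zeta\,d\zeta)+O(1).
\]
The angle of the tangent plane of the strip has a continuous branch, because the
parameter domain is simply connected. This branch is bounded along $\gamma$. By
the last statement of Lemma~\ref{lem:rot}, $\beta(s)=\Theta(s)+O(1)$. Since
$\Theta\ge-2\pi$, Lemma~\ref{lem:plane} yields
\begin{equation}\label{eq:upper}
 A(s)\le I_0\max_{[0,s]}\Theta+O(1).
\end{equation}

Suppose that the orbit of $\gamma(1)$ misses $D^s$. Then it stays in $\N$. It
cannot end up in $B(\delta')$ forever, since it would have entered $B(\delta)$
through $c^s$. Gaps between passes last at least $1$, so it spends infinite time
outside $B(\delta')$. By continuity $\sigma(s)\to\infty$ as $s\to1$.

By (\ref{eq:ineq}) we get $A(s)\to\infty$, and by (\ref{eq:upper}) the function
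$\Theta$ is unbounded above. Choose $s_n\to1$ with
$\Theta(s_n)=\max_{[0,s_n]}\Theta$. Then (\ref{eq:ineq}) and (\ref{eq:upper})
give $c\,\sigma(s_n)\le O(1)$, a contradiction.
\end{proof}

\section{The existence of homoclinic orbits.}\label{sec:hom}

\begin{defn}
An analytic arc $\gamma:[0,s_0]\to B(\delta)$ is \emph{incoming} if $u=0$ at
$\gamma(0)$ and $u,v>0$ at its other points. An analytic arc in $\Pi^u$ is
\emph{outgoing} if $v=0$ at its initial point and $v>0$ at its other points.
\end{defn}

\begin{lem}\label{lem:spiral}
Let $\gamma$ be incoming and $\tilde\gamma$ outgoing. The flow in $B(\delta)$
carries $\gamma$, without its initial point, to a curve in $\Pi^u$ which crosses
$\tilde\gamma$ transversally at infinitely many points. These points converge to
$\tilde\gamma(0)$, and the corresponding points of $\gamma$ converge to
$\gamma(0)$.
\end{lem}
\begin{proof}
On both arcs $Z$ is analytic, zero at the initial point and positive elsewhere.
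So near the initial points we can use $Z$ as the parameter, and all coordinates
are analytic in a fractional power of $Z$. Since $|\zeta|^2\ge2I_0$, the same
holds for $\arg\zeta$. On $\gamma$ we have $u\sim\mathrm{const}\cdot Z^\kappa$
with $\kappa>0$.

The flow preserves $Z$, which determines $|\zeta|$. By (\ref{eq:local}), the
image of $\gamma$ meets $\tilde\gamma$ when
\[
 \Delta(Z)=\arg\zeta|_\gamma+\frac{h_I}{\Lambda}\log\frac{\delta}{u|_\gamma}
 -\arg\zeta|_{\tilde\gamma}\ \in\ 2\pi\mathbb Z .
\]
As $Z\to0$, the product $Z\Delta'(Z)$ tends to $-\kappa h_I/\Lambda\ne0$. Hence
$\Delta$ is unbounded, and its derivative is nonzero for small $Z$.
\end{proof}

Let $z\in c^u$ lie on a homoclinic orbit contained in $\N$. Following this orbit
to $c^s$ defines an analytic Poincar\'e map $\Phi$ from a neighborhood of $z$ in
$\Pi^u$ to $\Pi^s$.

\begin{lem}\label{lem:coll}
If $z'\in c^u\setminus\{z\}$ is close to $z$, then there is no collision between
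$z'$ and $\Phi(z')$.
\end{lem}
\begin{proof}
Suppose not. Sliding a piece of a collision circle back along the flow gives an
analytic curve in $\Pi^u$ which meets $c^u$ at points accumulating at $z$. So it
contains a neighborhood of $z$ in $c^u$. Parametrize $c^u$ by
$\psi=\arg\zeta\in\Real$. On some interval of $\psi$ we now have an analytic
function $\tau(\psi)$ such that the orbit collides at time $\tau(\psi)$, without
having met $D^s$. Take a maximal such interval.

Since $\alpha$ vanishes along the collision circles, Stokes' theorem shows that
the action up to the collision is $-I_0\psi+O(1)$. By Lemma~\ref{lem:action}(a),
$\tau$ is bounded on bounded sets of $\psi$. So at a finite end point of the
interval the limit orbit collides too, without leaving $\N$ and hence without
meeting $D^s$. The first step of the proof extends $\tau$ past this point. Thus
the interval is $\Real$, and the action is negative for large $\psi$. This is
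impossible.
\end{proof}

\begin{thm}\label{thm:hom}
Let $\mu_0\in(0,1)$ and fix one of the regions $S$, $J$, $SJ$, the last only if
$\mu_0\ne1/2$. For all $(\mu,C)$ close enough to $(\mu_0,C_L(\mu_0))$ with
$C<C_L(\mu)$, exactly one of the following holds.
\begin{enumerate}
\item[(A)] The set $\N$ contains infinitely many transverse orbits homoclinic to
$L^*$, all free of collisions.
\item[(B)] The flow in $\N$ maps $c^u$ diffeomorphically onto $c^s$. Thus
$W^u=W^s$ is an embedded cylinder in $\N$, filled with homoclinic orbits.
\end{enumerate}
\end{thm}
\begin{proof}
The two cases exclude each other, since next to a transverse homoclinic orbit
some orbits of $W^u$ leave $\N$. Call a point $z\in c^u$ \emph{outer} if it lies
on a homoclinic orbit in $\N$ and $u\circ\Phi$ takes positive values on $c^u$
arbitrarily near $z$.

Assume first that there is an outer point $z$. By analyticity, $\Phi$ maps a
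one-sided neighborhood of $z$ in $c^u$ to an incoming arc contained in $W^u$.
Apply $R$ to the orbits through this arc. By the last paragraph of
Section~\ref{subsec:neck} we obtain a piece of $W^s$ which cuts $\Pi^u$ in an
outgoing arc. Lemma~\ref{lem:spiral} gives infinitely many transverse homoclinic
orbits in $\N$. Each makes two excursions from the neck. By Lemma~\ref{lem:coll}
and its mirror image, all but finitely many are free of collisions. So (A)
holds.

Assume now that there is no outer point. Let $c_*$ be the set of points of $c^u$
whose forward orbits meet $D^s$. It is open in $c^u$, and the time of the first
meeting is analytic on it. This is clear when the meeting is in $\inter D^s$,
and when it is on $c^s$ it holds because the point is not outer. By
Lemma~\ref{lem:key}, an end point of a component of $c_*$ would belong to $c_*$.
So $c_*$ is either empty or all of $c^u$.

If $c_*=c^u$, the image of $c^u$ is a simple closed curve in $D^s$. By Stokes'
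theorem it encloses the area $2\pi I_0$, which is the area of $D^s$. So it is
$c^s$, and (B) holds.

Suppose $c_*$ is empty. Then no orbit of $W^u$ crosses the neck or is
homoclinic. By symmetry no orbit of $W^s$ comes from the other side of the neck.
So no orbit from $D^u$ meets $D^s$ for the first time on $c^s$. By
Section~\ref{subsec:neck}, some point of $\inter D^u$ does reach $D^s$. Join it
to $c^u$ by a straight segment in the $\zeta$-plane. The points of the segment
which reach $D^s$ do so in its interior. They form an open set, on which the
time of the first meeting is smooth. By Lemma~\ref{lem:key} this set is the
whole segment. Its end point then lies in $c_*$, a contradiction.
\end{proof}

\section{Symmetric periodic and homoclinic orbits.}\label{sec:sym}

Throughout this section the parameters are as in Theorem~\ref{thm:hom}. The
symmetry reverses the circle $L^*$, so it fixes a point $z_0\in L^*$. Modulo the
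vector field, $DR(z_0)$ exchanges the half-lines tangent to $W^u$ and $W^s$.
Hence $du$ and $dv$ are nonzero and of equal sign on the tangent to $\Fix(R)$.
Thus $\Fix(R)$ is transverse to $\{u=0\}$ and $\{v=0\}$ at $z_0$, and one half
of it is an incoming arc.

\subsection{Symmetric homoclinic orbits.}

\begin{thm}\label{thm:symhom}
In case (A), $\N$ contains infinitely many symmetric transverse homoclinic
orbits free of collisions. In case (B) it contains exactly two symmetric
homoclinic orbits. Each of these orbits meets $\Fix(R)$ at a point where
$\Fix(R)$ is transverse to $W^u$.
\end{thm}
\begin{proof}
In case (A), take a transverse homoclinic orbit $o\subset\N$ without collisions,
and an $R$-invariant local section through $z_0$. By the inclination lemma
\cite{KH}, the backward images of a piece of $W^s$ along $o$ cut the section in
curves which converge in $C^1$ to $\{u=0\}$ from the side $u>0$. These curves
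cross $\Fix(R)$ transversally at points $z_n\ne z_0$ with $z_n\to z_0$. Their
mirror images lie in $W^u$, pass through $z_n$, and converge in $C^1$ to
$\{v=0\}$.

So for large $n$ the orbit of $z_n$ is symmetric, homoclinic and transverse. It
follows $L^*\cup o\cup R(o)$ closely, with $u,v\ge0$ in the neck, so it lies in
$\N$ and has no collision. A nonperiodic orbit meets $\Fix(R)$ only once, so
there are infinitely many such orbits.

In case (B), $R$ acts on the circle of orbits of the cylinder. An essential loop
on the cylinder has $\int\alpha=\pm2\pi I_0\ne0$, and $R^*\alpha=-\alpha$. So
$R$ reverses the orientation of this circle and fixes exactly two orbits. At the
point of $\Fix(R)$ on either of them, $DR$ is $-\mathrm{Id}$ on the tangent
plane of the cylinder. Hence $\Fix(R)$ is transverse to it.
\end{proof}

\subsection{Symmetric periodic orbits.}

\begin{thm}\label{thm:symper}
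In both cases $\N$ contains infinitely many geometrically different symmetric
periodic orbits. In case (A) they can be chosen free of collisions.
\end{thm}
\begin{proof}
Take an orbit $o$ from Theorem~\ref{thm:symhom}. Slide a piece of $\Fix(R)$
through $o$ back along $o$ to $\Pi^u$. The resulting analytic curve crosses
$c^u$ transversally, so one half of it is outgoing. Apply Lemma~\ref{lem:spiral}
to this arc and to the incoming half of $\Fix(R)$ at $z_0$. We get a sequence of
orbit segments with both ends on $\Fix(R)$, hence of symmetric periodic orbits.

The duration of a single stay in $B(\delta)$ tends to infinity along this
sequence, so infinitely many of the orbits are different. They follow
$L^*\cup o$ closely, with $u,v>0$ in the neck. So they lie in $\N$, and they
avoid collisions if $o$ does.
\end{proof}

\section{Symbolic dynamics on three symbols and transitions between the
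primaries.}\label{sec:symdyn}

Theorem~\ref{thm:hom} is locally uniform in $\mu$. So there is a continuous
function $\varepsilon(\mu)=\varepsilon(1-\mu)>0$ such that its conclusion holds
for both $S$ and $J$ on the connected open set
\[
 \PP=\{(\mu,C):\ 0<\mu<1,\ C_1(\mu)-\varepsilon(\mu)<C<C_1(\mu)\}.
\]
Let $\E_S,\E_J\subset\PP$ be the sets where case (B) occurs for the respective
region, and let $\E=\E_S\cup\E_J$.

\subsection{The exceptional parameters.}

\begin{thm}\label{thm:exc}
The set $\E$ is a proper closed real-analytic subset of $\PP$. In particular it
is nowhere dense and has measure zero. For every $\mu$ outside a discrete subset
of $(0,1)$, the values of $C$ with $(\mu,C)\in\E$ are isolated.
\end{thm}
\begin{proof}
Rotating the plane by $\pi$ and replacing $\mu$ by $1-\mu$ exchanges $S$ and
$J$. So it is enough to treat $\E_S$. It is closed because transverse homoclinic
orbits persist.

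Near a point of $\E_S$, the map $\Phi$ is defined along the whole circle $c^u$
and is analytic in $(\mu,C)$. The curve $\Phi(c^u)$ is close to $c^s$ and
encloses the same area. In case (B) it cannot enter $\inter D^s$, so it equals
$c^s$. Hence $\E_S$ is locally the zero set of the analytic function
$\int_{c^u}(u\circ\Phi)^2d\psi$, where $\psi=\arg\zeta$. As $\PP$ is connected,
it remains to find one point of $\PP\setminus\E_S$.

Write $x+\mu+iy=re^{i\theta}$ with $0<\theta<2\pi$, and let
$\Xi=\{\theta-2\dot r=\pi\}$. The symmetry preserves $\Xi$ and changes the sign
of $\dot r$, and $\Xi\cap\{\dot r=0\}\subset\Fix(R)$. By Lemma~\ref{lem:small}
in the Appendix there is an interval $[\mu_-,\mu_+]$ on which the unstable
separatrix of $L_1$ in $S$ crosses $\Xi$ transversally. The crossing point is
continuous in $\mu$, and $\dot r$ has opposite signs there for $\mu_-$ and
$\mu_+$.

Put $C=C_1(\mu)-\nu$ with a small fixed $\nu>0$. For $\mu\in[\mu_-,\mu_+]$ these
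parameters lie in $\PP$. The cylinder $W^u$ follows the separatrix and cuts
$\Xi$ transversally in a small closed curve $\Gamma_\mu$. The minimum of
$\dot r$ on $\Gamma_\mu$ is continuous in $\mu$ and changes sign. So for some
$\mu$ we have $\dot r\ge0$ on $\Gamma_\mu$, with equality at a point
$z\in\Fix(R)$.

Suppose that (B) holds for this $\mu$. Then $W^u$ is embedded and $R$-invariant,
so $\Gamma_\mu$ and $R(\Gamma_\mu)$ coincide near $z$. Since $\dot r\le0$ on
$R(\Gamma_\mu)$, an arc of $\Gamma_\mu$ lies in $\Fix(R)$. This gives infinitely
many symmetric homoclinic orbits and contradicts Theorem~\ref{thm:symhom}.

For the last statement, note that on each vertical interval of $\PP$ the set
$\E$ is discrete or is the whole interval. If whole intervals accumulated at some
$\mu\in(0,1)$, a local defining function of $\E$ would vanish identically.
\end{proof}

\subsection{Transitions between the primaries.}
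Let $(\mu,C)\in\PP\setminus\E$. By Theorem~\ref{thm:symhom} there are symmetric
transverse homoclinic orbits $o_S$ and $o_J$, free of collisions, on the two
sides of the neck. On each we fix a long $R$-invariant segment with both ends on
an $R$-invariant local section through $z_0$. The symbols $S$ and $J$ stand for
a passage close to these segments. The symbol $L$ stands for one turn close to
$L_1^*$, from the section back to it.

\begin{defn}
A sequence in $\{L,S,J\}^{\mathbb Z}$ is \emph{$n$-admissible} if any two of its
symbols from $\{S,J\}$ are separated by at least $n$ symbols $L$.
\end{defn}

\begin{thm}\label{thm:symdyn}
For every $(\mu,C)\in\PP\setminus\E$ there is $n$ such that each $n$-admissible
sequence is the itinerary of an orbit without collisions. This orbit is
\begin{enumerate}
\item periodic, if the sequence is periodic;
\item homoclinic to $L_1^*$, if the number of symbols $S,J$ is finite and
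positive;
\item symmetric, if the sequence is invariant under a reflection of $\mathbb Z$.
\end{enumerate}
In particular the flow has positive topological entropy.
\end{thm}
\begin{proof}
The set $L_1^*\cup o_S\cup o_J$ is compact, hyperbolic and $R$-invariant. An
$n$-admissible sequence defines a pseudo-orbit in it, which jumps from one
homoclinic orbit to the next in the middle of each finite block of symbols $L$.
The jumps tend to zero as $n\to\infty$. By the shadowing lemma and expansivity
\cite{KH}, for large $n$ exactly one orbit follows this pseudo-orbit closely. It
stays away from the collisions.

Uniqueness gives the first claim. It also gives the third, since $R$ reverses
itineraries. An orbit which remains close to $L_1^*$ converges to it, which
gives the second. Sequences with exactly $n$ symbols $L$ between consecutive
symbols $S,J$ form a full shift on two symbols with bounded return time, so the
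entropy is positive.
\end{proof}

\begin{rem}\label{rem:open}
One expects case (A) for all parameters. We have not proved that $\E$ is empty,
and at $L_2$ we have not proved that case (A) occurs. We also do not know
whether Theorem~\ref{thm:hom} extends, for every $\mu$, to all
$C\in(C_2,C_1)$. The exterior region and the heteroclinic orbits of
\cite{WZ,WZ2} are outside the scope of our method.
\end{rem}

\section{Appendix. The separatrix of $L_1$ for small mass ratios.}

The oscillation described here was found in \cite{LMS}, where its amplitude is
computed numerically from Hill's problem. We give a proof which needs no
numerical input.

With $r,\theta$ as in Section~\ref{sec:symdyn}, write $\Omega=r^2/2+1/r+\mu V$,
where $V=r_2^2/2+1/r_2-r^2/2-1/r$. For $G=r^2(\dot\theta+1)$ we have
\begin{gather*}
 \ddot r=G^2r^{-3}-r^{-2}+\mu V_r,\qquad \dot G=\mu V_\theta,\\
 C=2/r+2G-G^2/r^2-\dot r^2+2\mu V .
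\end{gather*}
Put $\eta=\mu^{1/3}$, $r=1+\eta X$, $\theta=\eta Y$, $G=1+\eta p$ and
$r_2=\eta d$. Let
\[
 U=\dot X,\qquad e=X-2p+iU,\qquad N=Y-2U .
\]
For bounded $X$ and $p$ we obtain
\begin{equation}\label{eq:scaled}
\begin{gathered}
 \dot Y=p-2X+O(\eta),\qquad \dot U=2p-X+\eta^2V_r+O(\eta),\qquad
 \dot p=\eta^2V_\theta,\\
 (C-3)/\eta^2=3p^2-|e|^2+2/d+O(\eta).
\end{gathered}
\end{equation}
On compact sets away from Jupiter this system converges smoothly, as
$\eta\to0$, to Hill's problem
\[
 \dot Y=p-2X,\qquad \dot U=2p-X-X/d^3,\qquad \dot p=-Y/d^3,\qquad d^2=X^2+Y^2 .
\]
Let $k=3^{-1/3}$. The point $L_1$ converges to the nondegenerate equilibrium
$X=-k$, $Y=U=0$, $p=-2k$, and $(C_1-3)/\eta^2=9k^2+O(\eta)$. On its energy level
in Hill's problem,
\begin{equation}\label{eq:jac}
 |e|^2=3p^2+2/d-9k^2,\qquad\mbox{equivalently}\qquad
 U^2+\dot Y^2=3X^2+2/d-9k^2 .
\end{equation}

\begin{lem}\label{lem:escape}
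Along the unstable separatrix of Hill's problem which leaves this equilibrium
towards $X<-k$, we have $N\to\infty$ and $Y\to\infty$, and $p$ tends to a finite
limit $p_\infty<-2k$.
\end{lem}
\begin{proof}
An eigenvector with eigenvalue $\lambda>0$ satisfies
$(\lambda^2+3)Y=-2\lambda(X+k)$. So $X<-k$ and $Y>0$ on a maximal interval
$(-\infty,t_1)$. There $d>k$, the function $p$ decreases from $-2k$, and
\begin{equation}\label{eq:N}
 \dot N=-3p+2X/d^3\ge-3p-6k>0 .
\end{equation}
Hence $N>0$, that is, $U<Y/2$. The function $\Psi=4Y-2U$ satisfies
\[
 \dot\Psi=2|X|(3-d^{-3}),\qquad \ddot Y=\Psi-4Y-Y/d^3 .
\]
For $E=\frac12\dot Y^2+2Y^2-\Psi Y-1/d+1/|X|$ we therefore get
\[
 \dot E=-\dot\Psi Y+U|X|\,(|X|^{-3}-d^{-3})
 \le-\tfrac32\,|X|\,Y(3-d^{-3})<0 .
\]
Here we used $0\le|X|^{-3}-d^{-3}\le3-d^{-3}$. Since $E\to0$ as $t\to-\infty$,
the function $E$ is negative.

Suppose $t_1<\infty$. The solution extends to $t_1$, because the vector field
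has linear growth for $d\ge k$. If $Y(t_1)=0$, then $E(t_1)=\dot Y^2/2\ge0$,
which is false. If $X(t_1)=-k$ and $Y(t_1)>0$, then $3X^2+2/d<9k^2$, contrary to
(\ref{eq:jac}). So $t_1=\infty$.

For $t\ge0$, (\ref{eq:N}) gives $\dot N\ge c|p|$ with some $c>0$. So $N$ grows at
least linearly. Since $|\dot p|\le d^{-2}\le3k$, we also get $p^2=O(1+N)$. By
(\ref{eq:jac}), $U^2\le3p^2$, so $Y=N+2U\ge N/2$ for large $t$. Finally
$|\dot p|\le Y^{-2}$ is integrable on $t\ge0$.
\end{proof}

\begin{lem}\label{lem:small}
For all small $\mu$, the unstable separatrix of $L_1$ in the Sun region crosses
$\Xi=\{\theta-2\dot r=\pi\}$ transversally at a point which depends continuously
on $\mu$. The value of $\dot r$ at this point takes both signs as $\mu\to0$.
\end{lem}
\begin{proof}
Fix a large time $t_0$ on the orbit of Lemma~\ref{lem:escape}. For small $\eta$
the separatrix of the PCR3BP, timed continuously in $\eta$, is close to this
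orbit at time $t_0$. Follow it from there as long as
\begin{equation}\label{eq:boot}
 |p-p_\infty|\le k/10,\qquad |e|\le3|p_\infty|,\qquad N(t_0)\le N\le\pi/\eta .
\end{equation}
Under these conditions $X$ and $U$ are bounded and $Y=N+O(1)$. So
$0<\theta<3\pi/2$, and $d\ge cN$ for some $c>0$. Also
$\eta^2|\nabla V|=O(d^{-2})$. Thus (\ref{eq:scaled}) gives
\begin{gather*}
 \dot p=O(N^{-2}),\qquad \dot N=-3p+O(\eta+N^{-2}),\qquad
 \dot e=-ie+O(\eta+N^{-2}),\\
 |e|^2=3p^2-9k^2+O(\eta+N^{-1}),
\end{gather*}
with constants independent of $t_0$ and $\eta$.

If $t_0$ is large and $\eta$ is small, then $\dot N$ lies between two positive
constants. So $p$ changes by $O(1/N(t_0))$ in total. Since $|p|\ge1.9k$, the last
formula gives $k\le|e|\le2|p_\infty|$. Hence (\ref{eq:boot}) persists until
$\eta N=\pi$. As $\eta N=\theta-2\dot r$, this is a transverse crossing of $\Xi$,
and it depends continuously on $\eta$.

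The crossing occurs after a physical time of order $1/\eta$, during which
$\arg e$ decreases with speed at least $1/2$. So the value of $\arg e$ at the
crossing, continued from time $t_0$, is continuous in $\eta$ and tends to
$-\infty$ as $\eta\to0$. Therefore $\dot r=\eta\,\im e$ takes both signs.
\end{proof}

\end{document}
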